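\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ani}{\mathrm{Ani}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Zpr}{\bZ_p^{\Delta}}
\newcommand{\ZN}{\bZ_p^{\mathcal N}}
\newcommand{\Zsyn}{\bZ_p^{\mathrm{syn}}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
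\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\fib}{fib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\title{Prismatic cohomology as a universal deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the infinitesimal deformations of the standard $p$-adic cohomology theories, viewed simply as functors from polynomial rings to $\bE_\infty$-algebras. Every deformation of de Rham cohomology is prismatic. More generally, the syntomification of $\bZ_p$ is a substack of the stack of all cohomology theories and is closed under deformations. As applications, we classify the deformations of Hodge cohomology in characteristic $p$ and show that the de Rham complex of a formal group of finite height at least two cannot be made functorial.
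\end{abstract}

\tableofcontents

\section{Introduction}

A $p$-adic cohomology theory can be specified in two ways. One can give its values, as a functor to $\bE_\infty$-algebras. Alternatively, following Drinfeld~\cite{drinfeld} and Bhatt--Lurie~\cite{bl1,bl2}, one can give a quotient of the ring scheme $W$ of Witt vectors and obtain the values as cohomology of stacks. The second description comes with an explicit parameter space. It is natural to ask whether this space sees all the ways in which the functor can move.

Let $A$ be a commutative ring in which $p$ is nilpotent. By a \emph{cohomology theory} over $A$ we mean a functor from finitely generated polynomial rings over $\bZ$ to $\bE_\infty$-algebras over $A$ which preserves finite coproducts. We write $\Coh(A)$ for the anima of these. The familiar examples come from
\begin{enumerate}[(i)]
\item the de Rham complex, which gives $\dR_A(R)=\Omega^*_{R/\bZ}\otimes A$;
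\item Cartier--Witt divisors, which form a stack $\Zpr$ and give crystalline, $q$-de Rham and all other forms of prismatic cohomology;
\item filtered Cartier--Witt divisors, which form a stack $\ZN$, glue to the syntomification $\Zsyn$, and give in addition Hodge cohomology and the Nygaard filtration.
\end{enumerate}
Locally, the theories in (ii) are deformations of the theory in (i). Our first result says that there are no others.

\begin{theorem}[Prismatic comparison]\label{thm:prismatic}
The map $\Zpr(A)\to\Coh(A)$ is fully faithful. A theory $\cH$ lies in its image if and only if $\cH\otimes_A B/J\simeq\dR_{B/J}$ for some faithfully flat $A$-algebra $B$ and some nilpotent ideal $J\subseteq B$.
\end{theorem}

Thus prismatic cohomology is the universal deformation of de Rham cohomology. No Frobenius, filtration or descent property is assumed of the deformation. Theorem~\ref{thm:prismatic} follows from the first of the three results below.

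\begin{theorem}[Syntomic comparison]\label{thm:syntomic}
The map $\Zsyn(A)\to\Coh(A)$ is fully faithful. If $J\subseteq A$ is a nilpotent ideal, then $\cH\in\Coh(A)$ lies in $\Zsyn(A)$ if and only if $\cH\otimes_AA/J$ lies in $\Zsyn(A/J)$.
\end{theorem}

\begin{theorem}[Hodge comparison]\label{thm:hodge}
Let $(A,\fm)$ be an Artinian local ring with residue field $\bF_p$. The anima of deformations to $A$ of the functor $R\mapsto\bigoplus_i\Omega^i_{R/\bF_p}[-i]$ on polynomial $\bF_p$-algebras is the quotient groupoid
$$\{(u,t)\in\fm\times\fm : ut=p\}/(1+\fm),\qquad\lambda\cdot(u,t)=(\lambda u,\lambda^{-1}t).$$
In particular, Hodge cohomology has no deformation to $\bZ/p^2$.
\end{theorem}

For a formal group law $G$ over a field $k$, put $\langle n\rangle=[n]_G(t)/t\in k[[t]]$. Devalapurkar and Misterka~\cite{dm} study the complex
\begin{equation}\label{eq:formal}
A[x]\to A[x]\,dx,\qquad x^n\mapsto\langle n\rangle x^{n-1}dx,
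\end{equation}
where $A$ is a $k[[t]]$-algebra. For the multiplicative group this is the $q$-de Rham complex, whose independence of coordinates was conjectured by Scholze~\cite{scholze} and proved $p$-adically by Bhatt--Scholze~\cite{bs}. The analogous statement fails at higher heights.

\begin{theorem}[Formal groups]\label{thm:formal}
Suppose that $k$ has characteristic $p$ and that $G$ has height $2\leq h<\infty$. Let $A=k[t]/t^m$ with $m\geq p^{2h}$. No deformation of $\dR_k$ to $A$ has value on $\bZ[x]$ equivalent to~\eqref{eq:formal}, even as an $A$-module.
\end{theorem}

The closest earlier results are the following. Bhatt, Lurie and Mathew~\cite{blm} showed that crystalline cohomology is the only lift to $\bZ_p$ of de Rham cohomology of smooth $\bF_p$-algebras, and Mondal~\cite{mondal} extended this to Artinian coefficient rings. In that situation the deformation is unique, whereas over $\bZ$, or for Hodge cohomology, there are many. Li and Mondal~\cite{li-mondal} computed the endomorphisms of de Rham cohomology. Answering a question of Drinfeld, Lahoti and Manam~\cite{lahoti-manam} proved that the syntomification embeds fully faithfully into ring stacks, and described the image in terms of underlying monoid stacks. The full faithfulness in Theorem~\ref{thm:syntomic} is therefore the $\bE_\infty$-version of a known result. The main point here, which to our knowledge is new, is that the image is closed under deformations.

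We take our method from the work of Antieau, H\"ubner, Kubrak and Nuiten on derived plethories~\cite[Thm.~1.5, Sec.~5.2]{ahkn}. To identify a colimit-preserving monad on derived rings, they check that it is flat on a generator and satisfies a \v{C}ech descent condition. Its right adjoint is then a classical ring scheme, which determines the monad. A cohomology theory is also a left adjoint, but it is usually not flat on $\bZ[x]$. We therefore replace $\bZ[x]$ by a cover which is perfect modulo $p$. This leads to a notion of \emph{framed} theory (Definition~\ref{def:framed}) and to the following result, on which the four theorems above rest.

\begin{theorem}[Theorem~\ref{thm:engine}]
Nilpotent quasi-ideals in $W$ embed fully faithfully into framed cohomology theories. Every deformation of the theory attached to such a quasi-ideal comes from a unique deformation of the quasi-ideal.
\end{theorem}

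Here is the idea of the proof. Flatness is inherited by deformations, so a deformation of the theory gives a quasi-ideal in the perfection $W^\flat=\lim_FW$. It remains to descend this quasi-ideal along $W^\flat\to W$. The obstructions lie in the cohomology of the kernel $K$ of this map, in Teichm\"uller weights at least $1$. But the weights of that cohomology are finite sums of distinct numbers $p^{-i}$ with $i\geq1$, and so are less than $1$. The idea of studying deformations through graded quasi-ideals in a perfect ring scheme is due to Mondal~\cite{mondal}.

\paragraph{Outline.}
Section~\ref{sec:quasi} attaches cohomology theories to quasi-ideals. Section~\ref{sec:rigid} compares quasi-ideals in $W$ and in $W^\flat$. In Section~\ref{sec:framed} we recover a quasi-ideal from its cohomology theory. The four theorems are deduced in Section~\ref{sec:comparison}.

\paragraph{Notation.}
The letters $A$, $A'$ and $B$ denote ordinary commutative rings in which $p$ is nilpotent. A \emph{thickening} is a surjection $A'\to A$ with nilpotent kernel $J$. We write $\Poly$, $\Ani$ and $\CAlg_A$ for finitely generated polynomial rings, animated commutative rings and $\bE_\infty$-algebras over $A$. Tensor products are derived, flat modules are discrete, and $p$-complete means derived $p$-complete. The Witt coordinates on $W$ are $x_n$, the ghost components are $w_n$, and $F$ and $V$ are Frobenius and Verschiebung. For a flat affine group scheme $G$ we write $\ell_G$ for the restriction of its cotangent complex to the identity section. Stacks are taken on $p$-nilpotent rings, with the usual cardinality bounds. By flat descent for modules, $\Coh$ is an fpqc stack.

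\section{Quasi-ideals and their cohomology}\label{sec:quasi}

This section collects the facts we need about Witt vectors and quasi-ideals. We use the following form of Nakayama's lemma throughout.

\begin{lemma}\label{lem:nakayama}
Let $A'\to A$ be a thickening and let $X$ be an $A'$-module spectrum. If $X\otimes_{A'}A$ is zero, or flat, then so is $X$.
\end{lemma}

\begin{proof}
Every discrete $A'$-module $N$ is a finite iterated extension of discrete $A$-modules. Hence $X\otimes_{A'}N$ is zero, respectively discrete, for all such $N$.
\end{proof}

\subsection{Tilting}

For a $p$-complete animated ring $C$, put $C^\flat=\lim_\varphi\pi_0(C)/p$, where $\varphi$ is Frobenius. If $S$ is a perfect $\bF_p$-algebra, then the $p$-completed cotangent complex of $W(S)$ vanishes, so that
\begin{equation}\label{eq:tilt}
\Map(W(S),C)\simeq\Hom(S,C^\flat).
\end{equation}
In particular, there is a natural ring map $\theta\colon W(C^\flat)\to C$.

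\begin{construction}
Let $P=\bZ[z^{1/p^\infty}]$, and let
$$\tau\colon\bZ[z_0,z_1,\ldots]\to\bZ[y_0,y_1,\ldots],\qquad z_i\mapsto y_i-py_{i+1}.$$
Let $Q$ be obtained from $\bZ[y_0,y_1,\ldots]$ by adjoining compatible $p$-power roots of all the $z_i$. Put $\overline Q=Q\otimes_{\bZ[y_0]}\bZ$, where $y_0\mapsto0$.
\end{construction}

\begin{lemma}\label{lem:test}
An animated ring $C$ is $p$-complete if and only if $\Map(\tau,C)$ is an equivalence. In that case $\Map(P,C)\simeq C^\flat$, and $\Map(Q,C)\to\Map(\bZ[y_0],C)$ is naturally identified with $\theta$.
\end{lemma}

\begin{proof}
The map $\Map(\tau,C)$ underlies the endomorphism $1-p\cdot\mathrm{shift}$ of the connective module $\prod_{\bN}C$. The fiber of this endomorphism is $\RHom(\bZ[1/p],C)$, which gives the first claim. Since $\tau$ is an isomorphism modulo $p$, the $p$-completions of $P$ and $Q$ are the Witt vectors of $\bF_p[z^{1/p^\infty}]$ and of $\bF_p[z_0^{1/p^\infty},z_1^{1/p^\infty},\ldots]$. In the latter, $y_0=\sum p^i[z_i]$. Now use~\eqref{eq:tilt} and the uniqueness of Teichm\"uller expansions.
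\end{proof}

Over $A$, consider the ring schemes $\bG_a^\flat(B)=B^\flat$ and $W^\flat(B)=W(B^\flat)$. As schemes, they are $\Spec A[z^{1/p^\infty}]$ and a countable power of it, so their cotangent complexes vanish. We have $W(B)^\flat=B^\flat$, and hence a map $\theta\colon W^\flat\to W$. We use two standard facts.
\begin{enumerate}[(a)]
\item The map $F\colon W\to W$ is faithfully flat. Its kernel $W[F]$ is isomorphic to the divided power additive group $\bG_a^\sharp$, with $W$ acting through $x_0$; see~\cite[Sec.~3.4]{bl1}.
\item There is an isomorphism $W^\flat\cong\lim_FW$ under which $\theta$ is the projection to the last term; see~\cite[Lem.~3.2]{bms}.
\end{enumerate}
Thus $\theta$ is faithfully flat. We denote its kernel by $K$.

The diagonalizable group $(\bG_a^\flat)^\times$ acts on every $W^\flat$-module scheme through Teichm\"uller lifts. This grades the ring of functions by $\bZ[1/p]$: a function $f$ has \emph{weight} $i$ if $f([a]m)=a^if(m)$. For example, $x_n\in\cO(W)$ has weight $p^n$.

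\subsection{Quasi-ideals}

\begin{definition}
Let $E$ be $W$ or $W^\flat$. A \emph{quasi-ideal} in $E$ over $A$ is a pair $q=(M,d)$, where $M$ is a flat affine $E$-module scheme over $A$ and $d\colon M\to E$ is an $E$-linear map with $d(m)m'=d(m')m$. A quasi-ideal in $W$ is \emph{nilpotent} if the function $x_0\circ d\in\cO(M)$ is nilpotent. We write $\QI(A)$ for the groupoid of nilpotent quasi-ideals in $W$, and $\QI^\flat(A)$ for the groupoid of all quasi-ideals in $W^\flat$.
\end{definition}

The notion is Drinfeld's~\cite{groupoid}; we have built flatness into it. The nerve $q_\bullet=E\times M^\bullet$ of the translation action of $M$ on $E$ is a simplicial ring scheme. The product on the ideal $M\subseteq q_1$ is $mm'=d(m)m'$. Conversely, suppose that a map from an ordinary ring to an animated ring has discrete fiber. Then the fiber satisfies the quasi-ideal identity, and its nerve is the \v{C}ech nerve of the map.

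\begin{construction}\label{con:theory}
For a quasi-ideal $q$ in $E$, define $\cH_q\colon\Poly\to\CAlg_A$ by
$$\cH_q(R)=\Tot\cO(\Hom(R,q_\bullet)).$$
If $R$ has $r$ variables, this is $\mathrm{R}\Gamma((E/M)^r,\cO)$, where $E/M$ is the quotient ring stack. For a quasi-ideal $q$ in $W$, let $q^\flat$ be the quasi-ideal $M^\flat=M\times_WW^\flat\to W^\flat$. Since $\theta$ is faithfully flat, pullback gives an equivalence $\cH_q\simeq\cH_{q^\flat}$.
\end{construction}

The next lemma plays the role that unipotence plays in~\cite{ahkn}.

\begin{lemma}\label{lem:EM}
Let $q=(M,d)$ be a quasi-ideal in $W$ and let $C=\cH_q(\bZ[x])$.
\begin{enumerate}[{\em (a)}]
\item The weights of $\cO(M)$ lie in $\bN$, and $\cO(M)_0=A$.
\item The functor $\cH_q$ is a cohomology theory, and its formation commutes with base change in $A$.
\item The natural map $\cO(W)\otimes_C\cO(W)\to\cO(W\times M)$ is an equivalence.
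\end{enumerate}
\end{lemma}

\begin{proof}
The multiplicative monoid $\mathbf{A}^1$ acts on $M$ through Teichm\"uller lifts, and $[0]$ acts by zero. This gives (a). It follows that the $n$th term of the normalized complex of $\cO(q_\bullet)$ has weights at least $n$. That complex is thus a direct sum of bounded complexes of flat modules. Base change and the K\"unneth formula follow, which proves (b).

For an $M$-equivariant $\cO(W)$-module $Y$, consider the natural map
$$\cO(W)\otimes_C\mathrm{R}\Gamma(M,Y)\to Y.$$
It is an equivalence for $Y=\cO(W)\otimes_AN$ when $N$ is flat with trivial action. The modules for which it is an equivalence are closed under extensions and filtered colimits. Now let $Y=\cO(W)\otimes_A\cO(M)$ with the diagonal action. This is the pushforward of the structure sheaf along $W\to W/M$, so $\mathrm{R}\Gamma(M,Y)=\cO(W)$. It is filtered by the submodules $\cO(W)\otimes_A\cO(M)_{\leq j}$, and by (a) the action on $\cO(M)_{\leq j}/\cO(M)_{\leq j-1}$ is trivial. This proves (c).
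\end{proof}

A cohomology theory extends uniquely to a colimit-preserving functor $\Ani\to\CAlg_A$, which we denote by the same letter.

\begin{lemma}\label{lem:perfect}
Let $q\in\QI(A)$. Then $\cH_q(\tau)$ is an equivalence, and the natural map $\cH_q(P)\to\cO(\Hom(P,W))=\cO(\bG_a^\flat)$ is an equivalence.
\end{lemma}

\begin{proof}
Totalizations of discrete modules commute with filtered colimits. The formula of Construction~\ref{con:theory} therefore remains valid for filtered colimits of polynomial rings. By Lemma~\ref{lem:test}, it suffices to show for each $A$-algebra $B$ that the rings $q_n(B)$ are $p$-complete and that the simplicial ring $q_\bullet(B)^\flat$ is constant.

Let $M_j\subseteq M(B)$ be the subgroup on which all functions of weights $1,\ldots,j$ vanish. Then $M(B)=\lim_jM(B)/M_j$. If $f\in\cO(M)$ has weight $i\geq1$, then $f(wm)$ has weight $i$ as a function of $w\in W$. It therefore vanishes for $w\in V^rW$ once $p^r>i$. Since $p$ is nilpotent in $W(B)/V^rW(B)$, each $M(B)/M_j$ is killed by a power of $p$. So $M(B)$ is $p$-complete, as is $W(B)$, and hence so is $q_n(B)$.

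The kernel of the surjection $q_n(B)/p\to B/p$ given by the first vertex is generated by $VW(B)$ and $n$ copies of $M(B)$. We have $V(w)^2=pV(w^2)$. If $(x_0\circ d)^e=0$, then $d(m)^e\in VW(B)$, so $m^{2e+1}=d(m)^{2e}m$ is divisible by $p$. A power of Frobenius therefore kills the kernel, and $q_n(B)^\flat\to B^\flat$ is an isomorphism. It follows that all the degeneracies $q_0(B)^\flat\to q_n(B)^\flat$ are isomorphisms.
\end{proof}

\section{Descent from the perfect Witt vectors}\label{sec:rigid}

We show that a quasi-ideal pulled back from $W$ remains so under deformation. Everything follows from a bound on weights.

\begin{lemma}\label{lem:weights}
For every discrete $A$-module $N$, the group cohomology $\mathrm{H}^*(K,N)$ is concentrated in weights less than $1$.
\end{lemma}

\begin{proof}
In $W^\flat=\lim_FW$, the Teichm\"uller lift $[a]$ projects to $[a^{1/p^j}]$ in the $j$th term. Thus $K=\lim K_j$, where $K_j=W[F^j]$ lies in the $j$th term. There are fpqc exact sequences
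$$0\to\bG_a^\sharp\to K_j\xrightarrow{F}K_{j-1}\to0$$
in which the coordinate on $\bG_a^\sharp$ has weight $p^{-j}$.

The graded dual of the coalgebra $\cO(\bG_a^\sharp)$ is a polynomial ring in one variable. So the cohomology of $\bG_a^\sharp$ with coefficients in $N$ consists of $N$ in degree $0$ and weight $0$, and $N$ in degree $1$ and weight $p^{-j}$. The group $K_{j-1}$ acts trivially on it, because $K_j$ is commutative. By the Hochschild--Serre spectral sequence and induction, the weights of $\mathrm{H}^*(K_j,N)$ are sums of distinct elements of $\{p^{-1},\ldots,p^{-j}\}$. These sums are less than $1$. Finally, $\mathrm{H}^*(K,N)=\operatorname{colim}_j\mathrm{H}^*(K_j,N)$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $A'\to A$ be a thickening. Let $G'$ be a flat affine commutative group scheme over $A'$ with an action of $(\bG_a^\flat)^\times$, and let $G=G'_A$. If $\ell_G$ is concentrated in weights at least $1$, then every equivariant homomorphism $K_A\to G$ lifts uniquely to an equivariant homomorphism $K_{A'}\to G'$.
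\end{lemma}

\begin{proof}
We use the obstruction theory for homomorphisms, as in~\cite[Chap.~VII]{illusie}. An equivariant homomorphism $K\to G'$ is the same as a map of cosimplicial graded algebras $\cO(G'^\bullet)\to\cO(K^\bullet)$ between the functions on the nerves. We lift successively along $A'/J^{i+1}\to A'/J^i$. Put $N=J^i/J^{i+1}$ and $Y^\bullet=N\otimes_A\cO(K_A^\bullet)$. A lift exists and is unique if the spectrum of maps of cosimplicial graded $\cO(G^\bullet)$-modules
$$L_{G^\bullet/A}\to Y^\bullet$$
vanishes.

The nerve of $G$ is a simplicial group scheme, so $L_{G^\bullet/A}\simeq\cO(G^\bullet)\otimes_A\ell_{G^\bullet}$. The cosimplicial object $\ell_{G^\bullet}\simeq\ell_G^{\oplus\bullet}$ has normalization $\ell_G$, placed in degree $1$. Under the stable Dold--Kan correspondence~\cite[Thm.~1.2.4.1]{ha}, it corresponds to the tower $\cdots=\ell_G[-1]=\ell_G[-1]\to0$. The spectrum in question is therefore the weight-preserving part of
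$$\RHom_A\big(\ell_G[-1],\,\fib(\Tot Y^\bullet\to Y^0)\big).$$
The source lies in weights at least $1$. By Lemma~\ref{lem:weights}, the target lies in weights less than $1$. So the spectrum vanishes.
\end{proof}

Let $q=(M,d)\in\QI(A)$. Since $\ell_{W^\flat}=0$, we have
\begin{equation}\label{eq:colie}
\ell_{M^\flat}\simeq\operatorname{cofib}(\ell_W\to\ell_M).
\end{equation}
By Lemma~\ref{lem:EM}(a), $\cO(M)$ has a simplicial resolution by polynomial algebras on generators of weights at least $1$. Hence~\eqref{eq:colie} lies in weights at least $1$. Its weight $1$ part is the cofiber of $d^*\colon\cO(W)_1\to\cO(M)_1$.

\begin{proposition}\label{prop:descent}
The functor $\QI(A)\to\QI^\flat(A)$, $q\mapsto q^\flat$, is fully faithful. For a thickening $A'\to A$, an object of $\QI^\flat(A')$ lies in the essential image as soon as its reduction does.
\end{proposition}

\begin{proof}
For $q\in\QI(A)$ there is an exact sequence $0\to K\xrightarrow{s}M^\flat\to M\to0$, and $d\circ s$ is the inclusion of $K$ in $W^\flat$. We claim that every equivariant homomorphism $f\colon K\to M$ is zero. Otherwise, let $i\geq1$ be minimal with $f^*\cO(M)_i\neq0$. Then $f^*\cO(M)_i$ consists of primitive elements, so $\mathrm{H}^1(K,A)$ is nonzero in weight $i$. This contradicts Lemma~\ref{lem:weights}. By the claim, every isomorphism $q_1^\flat\cong q_2^\flat$ is the identity on $K$. It therefore comes from a unique isomorphism $q_1\cong q_2$.

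Now let $(G',d')\in\QI^\flat(A')$ reduce to $q^\flat$. By~\eqref{eq:colie} and Lemma~\ref{lem:lift}, the map $s$ lifts uniquely to an equivariant homomorphism $s'\colon K_{A'}\to G'$. Let $B$ be an $A'$-algebra and let $w\in W^\flat(B)$. The equivariant homomorphisms $\kappa\mapsto s'(w\kappa)$ and $\kappa\mapsto ws'(\kappa)$ agree modulo $JB$, so they are equal by Lemma~\ref{lem:lift} over $B$. Thus $s'$ is $W^\flat$-linear. Since $W^\flat$ is formally \'etale, $d'\circ s'$ is the inclusion of $K$.

It follows that the affine map $d'\colon G'\to W^\flat$ is equivariant for translation by $K$. It descends along the $K$-torsor $\theta$ to an affine map $M'=G'/K\to W$, and $G'=M'\times_WW^\flat$. The scheme $M'$ is flat over $A'$ because $G'$ is. For sections $\kappa$ of $K$ and $g$ of $G'$, the quasi-ideal identity gives
$$\kappa g=d'(s'\kappa)g=d'(g)s'(\kappa)\in s'(K).$$
So $K$ acts by zero on $M'$, and $M'$ is a $W$-module. The quasi-ideal identity descends to $M'$, and nilpotence can be checked modulo $J$.
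\end{proof}

\section{Framed cohomology theories}\label{sec:framed}

We now recover quasi-ideals from cohomology theories. A theory $\cH$ has a right adjoint $\cR_\cH\colon\CAlg_A\to\Ani$, characterized by
$$\Map(R,\cR_\cH(B))\simeq\Map_{\CAlg_A}(\cH(R),B).$$
Its restriction to ordinary $A$-algebras is an fpqc sheaf of animated rings. We do not claim that $\cR_{\cH_q}$ equals $W/M$. The following definition, modeled on that of a derived flat plethory in~\cite{ahkn}, isolates the part of the right adjoint that we can control.

\begin{definition}\label{def:framed}
A cohomology theory $\cH$ over $A$ is \emph{flat} if
\begin{enumerate}[(a)]
\item $\cH(\tau)$ is an equivalence, and
\item $\cH(P)$ and $\cH(\overline Q)$ are flat $A$-algebras.
\end{enumerate}
By Lemma~\ref{lem:test}, the values of $\cR_\cH$ are then $p$-complete, and $\cR_\cH^\flat=\Spec\cH(P)$ is a ring scheme. A \emph{framing} of a flat theory is an isomorphism of ring schemes $\alpha\colon\bG_a^\flat\to\cR_\cH^\flat$. We write $\Coh^\fr(A)$ for the anima of framed flat theories.
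\end{definition}

\begin{lemma}\label{lem:framing}
Let $A'\to A$ be a thickening and let $\cH'\in\Coh(A')$ have flat reduction $\cH$. Then $\cH'$ is flat, and every framing of $\cH$ lifts uniquely to $\cH'$.
\end{lemma}

\begin{proof}
Flatness follows from Lemma~\ref{lem:nakayama}. If $\cH$ is framed, then the cotangent complex of $\cH'(P)$ over $A'$ vanishes, since it does so modulo $J$. For each $A'$-algebra $B$, the ring maps $\cR_{\cH'}(B)^\flat\to\cR_\cH(B/JB)^\flat$ and $B^\flat\to(B/JB)^\flat$ are then both bijective. This gives the unique lift.
\end{proof}

\begin{construction}\label{con:psi}
Let $\cH$ be framed. For each $A$-algebra $B$ we have a natural map of animated rings
$$\theta_\cH\colon W^\flat(B)\xrightarrow{W(\alpha)}W(\cR_\cH(B)^\flat)\xrightarrow{\theta}\cR_\cH(B).$$
By Lemma~\ref{lem:test}, its fiber is $\Map(\overline Q,\cR_\cH(B))=\Hom_A(\cH(\overline Q),B)$. The fiber is thus discrete and represented by a flat affine scheme. It defines a quasi-ideal $\Psi(\cH)\in\QI^\flat(A)$, whose formation commutes with base change.

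The nerve $\Psi(\cH)_\bullet$ is the \v{C}ech nerve of $\theta_\cH$, so it is augmented over $\cR_\cH$. By adjunction, the universal point of $\Hom(R,\Psi(\cH)_n)$ gives a map $\cH(R)\to\cO(\Hom(R,\Psi(\cH)_n))$, natural in $n$ and in $R\in\Poly$. Totalizing, we obtain a natural transformation
$$c_\cH\colon\cH\to\cH_{\Psi(\cH)}.$$
\end{construction}

Asking that $c_\cH$ be an equivalence is our version of the \v{C}ech descent condition of~\cite{ahkn}.

\begin{lemma}\label{lem:reconstruct}
Let $q=(M,d)\in\QI(A)$. The theory $\cH_q$ is flat and naturally framed. There is a natural isomorphism $\Psi(\cH_q)\cong q^\flat$, under which $c_{\cH_q}$ is the equivalence of Construction~\ref{con:theory}. Moreover, $W/M\to\cR_{\cH_q}$ is a monomorphism of sheaves.
\end{lemma}

\begin{proof}
Write $\cR=\cR_{\cH_q}$ and $C=\cH_q(\bZ[y_0])$. The definition of $\cH_q$ is adjoint to an augmentation $q_\bullet\to\cR$. By Lemma~\ref{lem:EM}(c), this identifies $q_\bullet$ with the \v{C}ech nerve of $W\to\cR$. Hence $W/M\to\cR$ is a monomorphism, and the fiber of $W\to\cR$ is $M$.

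By Lemma~\ref{lem:perfect}, $\cH_q(\tau)$ is an equivalence and $W\to\cR$ induces an isomorphism on tilts. This is the framing. By naturality of $\theta$, the map $\theta_{\cH_q}$ is the composite $W^\flat\to W\to\cR$. Now $\cH_q(Q)$ is a countable tensor power of $\cH_q(P)$, so it is discrete, and it represents $W^\flat$ by Lemma~\ref{lem:test}. The map $C\to\cH_q(Q)$ is therefore the composite $C\to\cO(W)\to\cO(W^\flat)$. Using Lemma~\ref{lem:EM}(c) again, we find
$$\cH_q(\overline Q)\simeq\cO(W^\flat)\otimes_{\cO(W)}\big(\cO(W)\otimes_CA\big)\simeq\cO(W^\flat)\otimes_{\cO(W)}\cO(M)=\cO(M^\flat).$$
This is flat, and $\Psi(\cH_q)\cong q^\flat$. The augmentation of $q^\flat_\bullet$ factors through that of $q_\bullet$, which identifies $c_{\cH_q}$.
\end{proof}

\begin{theorem}\label{thm:engine}
The map $\QI(A)\to\Coh^\fr(A)$, $q\mapsto\cH_q$, is fully faithful. For every thickening $A'\to A$, the induced map
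$$\QI(A')\to\QI(A)\times_{\Coh(A)}\Coh(A')$$
is an equivalence.
\end{theorem}

\begin{proof}
Use Proposition~\ref{prop:descent} to regard $\QI(A)$ as a full subgroupoid of $\QI^\flat(A)$. Let $X(A)\subseteq\Coh^\fr(A)$ be the full subanima of those $\cH$ for which $\Psi(\cH)$ lies in $\QI(A)$ and $c_\cH$ is an equivalence. By Lemma~\ref{lem:reconstruct}, the map $q\mapsto\cH_q$ lands in $X(A)$ and has $\Psi$ as a left inverse.

For $\cH\in X(A)$, the equivalence $c_\cH$ is natural in $\cH$. By construction it is compatible with the maps from $W^\flat$ to the two right adjoints, and hence with the framings. So $\Psi$ is also a right inverse, and $\QI(A)\simeq X(A)$. This proves the first claim.

By Lemma~\ref{lem:framing}, we may replace $\Coh$ by $\Coh^\fr$ in the second claim. It then suffices to show that a framed theory $\cH'$ over $A'$ lies in $X(A')$ if its reduction $\cH$ lies in $X(A)$. The quasi-ideal $\Psi(\cH')$ reduces to $\Psi(\cH)$. By Proposition~\ref{prop:descent}, it is therefore $q'^\flat$ for some $q'\in\QI(A')$. We obtain a map
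$$c_{\cH'}\colon\cH'\to\cH_{q'^\flat}\simeq\cH_{q'}.$$
By Lemma~\ref{lem:EM}(b), its base change to $A$ is the equivalence $c_\cH$. So it is an equivalence by Lemma~\ref{lem:nakayama}.
\end{proof}

\section{Comparison results}\label{sec:comparison}

We apply Theorem~\ref{thm:engine} to the quasi-ideals which arise in prismatic cohomology.

\subsection{Filtered Cartier--Witt divisors}

We recall the definitions from~\cite[Sec.~3.1]{bl1} and~\cite[Secs.~5.2, 5.3, 6.1]{bhatt}; see also~\cite{drinfeld}. A \emph{Cartier--Witt divisor} over $A$ is a map $I\to W$ from an invertible $W$-module which is locally multiplication by a Witt vector $\xi=(\xi_0,\xi_1,\ldots)$ with $\xi_0$ nilpotent and $\xi_1$ a unit. For a line bundle $L$, let $L^\sharp$ be the corresponding twist of $\bG_a^\sharp$. A \emph{filtered Cartier--Witt divisor} is a map of affine $W$-module schemes $d\colon M\to W$ which fits into a map of exact sequences
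$$\begin{array}{ccccccccc}
0&\to&L^\sharp&\to&M&\to&F_*I&\to&0\\
&&\downarrow{\scriptstyle t}&&\downarrow{\scriptstyle d}&&\downarrow\\
0&\to&\bG_a^\sharp&\to&W&\xrightarrow{F}&F_*W&\to&0,
\end{array}$$
where $t$ is induced by a map $L\to A$ and the right vertical map comes from a Cartier--Witt divisor. We use the following facts from these references.
\begin{enumerate}[(1)]
\item These objects form fpqc stacks $\Zpr$ and $\ZN$. A filtered Cartier--Witt divisor is a quasi-ideal, and it determines the diagram.
\item There are open immersions $j_\HT,j_\dR\colon\Zpr\to\ZN$ with disjoint images. The first regards $I\to W$ itself as a filtered divisor, for which $t$ is nilpotent. The second pulls $I\to W$ back along $F$. Its image is the locus where $t$ is invertible.
\item The stack $\Zsyn$ is obtained from $\ZN$ by gluing these two open substacks. The map $\ZN\to\Zsyn$ is an \'etale cover, $\Zpr$ is open in $\Zsyn$, and
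\begin{equation}\label{eq:groupoid}
\ZN\times_{\Zsyn}\ZN\simeq\ZN\sqcup\Zpr\sqcup\Zpr.
\end{equation}
\item The theory attached to the Cartier--Witt divisor $p\colon W\to W$ is $\dR_A$; see~\cite[Secs.~2.5, 2.6]{bhatt}.
\end{enumerate}
For a filtered divisor, the function $x_0(F\circ d)=(x_0\circ d)^p+p(x_1\circ d)$ is locally a multiple of $\xi_0$. Hence $x_0\circ d$ is nilpotent, and $\ZN$ is a full substack of $\QI$. Descent along $F$ gives an equivalence $\cH_{j_\HT I}\simeq\cH_{j_\dR I}$, so the map $\ZN\to\Coh$ factors through $\Zsyn$.

\begin{proposition}\label{prop:admissible}
Let $A'\to A$ be a thickening. If $(M',d')\in\QI(A')$ reduces to a filtered Cartier--Witt divisor $(M,d)$, then it is a filtered Cartier--Witt divisor.
\end{proposition}

\begin{proof}
Let $G$ be a flat affine $W$-module scheme for which $\cO(G)_1$ is invertible, with dual $L_G$. Iterated comultiplication gives maps $\cO(G)_n\to\cO(G)_1^{\otimes n}$. These form a map of graded Hopf algebras to the divided power algebra on $\cO(G)_1$, and so define a homomorphism
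$$i_G\colon L_G^\sharp\to G.$$
It commutes with base change, is natural for equivariant homomorphisms, and is the identity when $G=L^\sharp$. An element $w$ of $W$ acts on $\cO(G)_1$ by a scalar. As a function of $w$, this scalar has weight $1$ and takes the value $1$ at $1$, so it is $x_0$. By naturality, $i_G$ is therefore $W$-linear. For $G=W$ it is the inclusion of $W[F]$.

The augmentation ideal of $\cO(F_*I)$ lies in weights at least $p$. Hence $\cO(M)_1=L^\vee$, and $i_M$ is the given inclusion. The flat module $\cO(M')_1$ reduces to $L^\vee$, so it is invertible. Write $L'$ for its dual.

The locus in $M$ of points which map to a generator of $F_*I$ is an affine open subscheme that surjects onto $\Spec A$. The corresponding open subscheme of $M'$ is faithfully flat over $A'$. The claim is fpqc local, so we may assume that there is a point $m\in M'(A')$ whose reduction maps to a generator.

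By naturality, the restriction of $w\mapsto wm$ to $W[F]$ factors through a $W$-linear map $\bG_a^\sharp\to L'^\sharp$. Let $M''$ be the pushout of $W\leftarrow\bG_a^\sharp\to L'^\sharp$. It is an extension of $F_*W$ by $L'^\sharp$, and in particular it is flat and affine. The induced map $M''\to M'$ is an isomorphism modulo $J$, and hence an isomorphism.

By naturality again, $d'$ carries $L'^\sharp$ into $W[F]$ by a map induced from some $L'\to A'$. It therefore induces multiplication by some $\xi'\in W(A')$ on $F_*W$. Finally, $\xi'_0$ is nilpotent and $\xi'_1$ is a unit, because this holds modulo $J$.
\end{proof}

Together with Theorem~\ref{thm:engine}, this shows that $\ZN\to\Coh$ is formally \'etale. That is, for every thickening $A'\to A$,
\begin{equation}\label{eq:etale}
\ZN(A')\simeq\ZN(A)\times_{\Coh(A)}\Coh(A').
\end{equation}

\subsection{Syntomic and prismatic cohomology}

\begin{proof}[Proof of Theorem~\ref{thm:syntomic}]
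For full faithfulness, we must identify $\ZN\times_{\Coh}\ZN$ with~\eqref{eq:groupoid}. Let $q_1,q_2\in\ZN(A)$, and let $f\colon\cH_{q_1}\simeq\cH_{q_2}$. The two framings differ by an automorphism of the ring scheme $\bG_a^\flat$. The automorphisms of the multiplicative monoid $\Spec A[z^{1/p^\infty}]$ are locally of the form $z\mapsto z^{p^r}$. So $f$ identifies $\alpha_1$ with $\alpha_2\circ\varphi^r$ for a locally constant integer $r$, which we may assume to be constant.

Given a framed theory $\cH$ and a residue field $k$ of $A$, let $\mu$ be the least weight in which the co-Lie complex of $\Psi(\cH)_k$ is nonzero. Replacing $\alpha$ by $\alpha\circ\varphi$ multiplies all weights by $p$. For a filtered divisor, \eqref{eq:colie} shows that $\mu=1$ if $t$ vanishes in $k$. In particular, $\mu=1$ on the image of $j_\HT$. Since $F\circ\theta=\theta\circ W(\varphi)$, the framed theory of $j_\dR I$ is that of $j_\HT I$ with $\alpha$ replaced by $\alpha\circ\varphi$. Thus $\mu=p$ wherever $t$ is invertible.

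We have $\mu(q_1)=p^r\mu(q_2)$ at every point, so $r\in\{0,1,-1\}$. By Theorem~\ref{thm:engine}, the equivalences with $r=0$ are the isomorphisms $q_1\cong q_2$. If $r=1$, then $t$ is invertible for $q_1$, so $q_1=j_\dR I$ for a unique $I$. The equivalences with $r=1$ are then the framed equivalences $\cH_{j_\HT I}\simeq\cH_{q_2}$, that is, the isomorphisms $j_\HT I\cong q_2$. The case $r=-1$ is symmetric. These are the three components of~\eqref{eq:groupoid}.

Thus $\Zsyn$ is a substack of $\Coh$, and membership in it can be checked \'etale locally. \'Etale covers lift along thickenings. For the second claim we may therefore assume that $\cH\otimes_AA/J$ comes from $\ZN(A/J)$, and we conclude by~\eqref{eq:etale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prismatic}]
As $\Zpr$ is open in $\Zsyn$, it too is a substack of $\Coh$ which is closed under deformations. If $\cH\otimes_AB/J\simeq\dR_{B/J}$, it follows from (4) that $\cH\otimes_AB$ lies in $\Zpr(B)$. Hence $\cH$ lies in $\Zpr(A)$ by descent.

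Conversely, a Cartier--Witt divisor is Zariski locally given by $\xi=[\xi_0]+V(v)$ with $v$ a unit. After a faithfully flat extension $A\to B$, we have $v=F(v')$ for a unit $v'$. Modulo the nilpotent ideal $J=(p,\xi_0)$ this gives $\xi=v'V(1)=v'p$.
\end{proof}

\begin{remark}
One may prefer to define cohomology theories on all smooth algebras. With $p$-nilpotent coefficients, de Rham and Hodge cohomology are left Kan extended from polynomial algebras and satisfy the K\"unneth formula. By Lemma~\ref{lem:nakayama}, every deformation of either functor inherits both properties. Our results thus classify the deformations of these functors on smooth algebras, with no conditions imposed on the deformation.
\end{remark}

\subsection{Hodge cohomology in characteristic $p$}

By definition, an $A$-point of $\bF_p^{\mathcal N}$ consists of $(M,d)\in\ZN(A)$ and a map of animated rings $\bF_p\to(W/M)(A)$. By~\cite[Secs.~3.3, 5.4]{bhatt},
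$$\bF_p^{\mathcal N}\simeq\Spf\big(\bZ_p[u,t]/(ut-p)\big)/\bG_m,$$
where the formal spectrum is $p$-adic and $u$ and $t$ have opposite weights $\pm1$. Over $\bF_p$, the point $u=t=0$ gives Hodge cohomology and the point $u=0$, $t=1$ gives de Rham cohomology.

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
Let $\Coh_{\bF_p}(A)$ be defined like $\Coh(A)$, using polynomial $\bF_p$-algebras. A deformation of Hodge cohomology preserves finite coproducts by Lemma~\ref{lem:nakayama}, so it is a point of this anima. Passing to right adjoints, such a point consists of a theory $\cH\in\Coh(A)$ and a lift of $\cR_\cH$ to animated $\bF_p$-algebras. Since $A$ is initial in $\CAlg_A$, a lift is a map $\bF_p\to\cR_\cH(A)$. This is the same as a path from $p$ to $0$ in $\cR_\cH(A)$.

For $\cH=\cH_q$, the map $W/M\to\cR_\cH$ is a monomorphism by Lemma~\ref{lem:reconstruct}. It therefore induces an equivalence on these path spaces, and
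$$\bF_p^{\mathcal N}\simeq\ZN\times_{\Coh}\Coh_{\bF_p}.$$
By~\eqref{eq:etale}, the map $\bF_p^{\mathcal N}\to\Coh_{\bF_p}$ is formally \'etale. The groupoid in the statement is the groupoid of lifts to $A$ of the point $u=t=0$.
\end{proof}

The point $u=0$, $t=1$ has a contractible groupoid of lifts. So the same argument recovers Mondal's theorem.

\subsection{Formal groups}

For a Witt vector $\xi$ over any ring, let $C_n(\xi)$ be the weight $n$ part of the normalized complex of $\cO(q_\bullet)$, where $q=(W\xrightarrow{\xi}W)$. This is a bounded complex of finite free modules. It commutes with base change and depends only on the $\xi_i$ with $p^i\leq n$.

\begin{lemma}\label{lem:torsion}
Let $k$ be a field of characteristic $p$. Suppose that $\xi\in W(k[[t]])$ reduces to $p$ modulo $t$, and that $\xi_0$ has finite order of vanishing $e$. For $n\geq1$ with $p$-adic valuation $j$, the complex $C_n(\xi)$ is equivalent to
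$$k[[t]]\xrightarrow{\ t^{e(1+p+\cdots+p^j)}\ }k[[t]],$$
placed in cohomological degrees $0$ and $1$.
\end{lemma}

\begin{proof}
Over $k$, multiplication by $p=VF$ on $W$ has kernel $\bG_a^\sharp$ and cokernel $\bG_a$. So $W/p$ is a $\bG_a^\sharp$-gerbe over $\bG_a$. Its cohomology is $k[x]$ in degree $0$ and $k[x]\eta$ in degree $1$, where $x$ and $\eta$ have weight $1$. It follows that $C_n(\xi)$ is equivalent to a complex $k[[t]]\to k[[t]]$ given by a single element. We find the order of this element from the divisor of the complex in the sense of Knudsen--Mumford~\cite[Chap.~II]{km}.

Consider the universal Witt vector over $\Lambda=\bZ_{(p)}[\xi_0,\ldots,\xi_r]$, where $p^r\leq n<p^{r+1}$. On the locus where $w_0(\xi),\ldots,w_r(\xi)$ are invertible, $\xi$ is invertible in the Witt vectors of length $r+1$, so $C_n$ is acyclic. This locus contains the generic point of the divisor $p=0$.

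Over $\Lambda[1/p]$, ghost coordinates identify $C_n$ with the weight $n$ part of
$$\bigotimes_{i=0}^r\Big(\Lambda[1/p][g_i]\xrightarrow{\ w_i(\xi)\,d\ }\Lambda[1/p][g_i]\,dg_i\Big),$$
where $g_i$ has weight $p^i$. At the generic point of the divisor $w_i(\xi)=0$, all factors except the $i$th are equivalent to the base ring. There the cohomology of $C_n$ has length one and lies in degree $1$ if $p^i$ divides $n$, and it vanishes otherwise. The divisor of $C_n$ is therefore that of $w_0(\xi)\cdots w_j(\xi)$. This divisor is compatible with the base change to $k[[t]]$, where $w_i(\xi)=\xi_0^{p^i}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Suppose that $\cH$ is such a deformation. By Theorem~\ref{thm:prismatic}, it comes from a Cartier--Witt divisor which lifts $p$. Since $A$ is local, this divisor is given by some $\xi\in W(A)$ reducing to $p$. Lift $\xi$ to $W(k[[t]])$ so that $\xi_0$ has finite order $e\geq1$. By Lemma~\ref{lem:torsion}, $\mathrm{H}^1(\cH(\bZ[x]))$ is a direct sum of cyclic $A$-modules whose lengths are the numbers
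$$\min\{e(1+p+\cdots+p^j),\,m\},\qquad j\geq0.$$

On the other hand, $\langle n\rangle$ has order $p^{hj}-1$ when $n$ has $p$-adic valuation $j$. So the nonzero cyclic summands of the first cohomology of~\eqref{eq:formal} have lengths $\min\{p^{hj}-1,m\}$ for $j\geq1$. The two smallest of these are $p^h-1$ and $p^{2h}-1$.

The set of lengths is an invariant of the module. Comparing the smallest lengths gives $e=p^h-1$. Since $h\geq2$, we then have
$$p^h-1<e(1+p)<p^{2h}-1<m.$$
Thus $e(1+p)$ occurs in the first list but not in the second, which is a contradiction.
\end{proof}

\end{document}
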